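\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Density of States of Supercritical Percolation]{An Absolutely Continuous Part\\ in the Density of States of Supercritical Percolation}
\author{Claude}
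\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; Secondary 47B80, 82B44}
\keywords{Quantum percolation, density of states, expected spectral measure, absolute continuity, multiscale analysis, unique continuation.}

\begin{abstract}
The subject of this paper is the density of states of Bernoulli bond percolation on $\Z^d$, that is, the expected spectral measure of its adjacency operator.

It is shown that this measure has a non-zero absolutely continuous part for every $d\ge2$ and every $p>p_c$. The mass of this part within distance $\delta$ of the spectral edge is at least $\exp(-C\delta^{-d/2})$. Bordenave, Sen and Vir\'ag proved that a continuous part exists when $d=2$, and asked whether the same holds in every dimension. The result answers their question and strengthens their theorem in the plane.

The proof follows a single localized eigenvalue through a multiscale analysis. Unique continuation fails on percolation clusters. It is replaced by a probabilistic statement, which says that the eigenfunction takes every small order of magnitude at many distant places. Resampling the graph at these places smooths the law of the eigenvalue at every scale.
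\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A percolation graph is obtained from the lattice $\Z^d$ by keeping each edge independently with probability $p$. Its \textit{density of states} is the limit of the empirical eigenvalue distribution of its adjacency matrix in large boxes. Below the critical probability $p_c$, all clusters are finite and this measure is purely atomic. For $p=1$, it is absolutely continuous. In between, it has a dense set of atoms, and the question is what else it contains.

Bordenave, Sen and Vir\'ag \cite{BSV} proved that for $d=2$ and $p>p_c$ the atoms do not carry all the mass. They asked whether this remains true in every dimension. Their method bounds multiplicities of eigenvalues, and so it cannot tell an absolutely continuous part from a singular continuous one. For Galton--Watson trees, this second issue was recently resolved in \cite{BCS} by means of the recursive structure of the tree.

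The main result of this paper is that the density of states has a non-zero absolutely continuous part for every $d\geq2$ and every $p>p_c$ (Theorem~\ref{thm:main}). So $p_c$ is the threshold at which such a part appears. Near the spectral edge, this part has the same Lifshitz exponent $d/2$ as the whole measure.

There are two obstacles. The randomness is discrete, so there is no parameter over which eigenvalues can be averaged. Also, an eigenfunction on the infinite cluster can vanish outside a finite set, and then its eigenvalue is insensitive to distant edges.

The proof attaches a large fully open cube, called the \textit{well}, to the infinite cluster. This creates an eigenvalue $\lambda$ with a decaying eigenfunction $\psi$. The cluster contains many \textit{switches}, which are dangling paths whose length can be changed without changing the probability of the configuration. A switch at a place where $|\psi|$ is of order $e^{-t}$ moves $\lambda$ by about $e^{-2t}$. The central step (Proposition~\ref{prop:cliff}) shows that $|\psi|$ is very unlikely to drop abruptly all along a long path. Since $d\geq 2$, the boundary of the region where $|\psi|\ge e^{-t}$ contains long paths. Hence, for each large $t$, there are many switches where $|\psi|$ is of order $e^{-t}$. Their effects on $\lambda$ add up almost linearly, and they smooth its law at the scale $e^{-2t}$. In turn, this smoothness keeps $\lambda$ away from the exceptional energies at which the next step of the construction could fail.

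Section~\ref{sec:model} states the theorem and introduces switches. Section~\ref{sec:msa} develops a multiscale analysis at non-exceptional energies. The eigenvalue of the well and the level sets of its eigenfunction are studied in Section~\ref{sec:well}. Section~\ref{sec:ac} proves the smoothing estimate and the theorem.

Three published results are used: the chemical distance estimate of \cite{AP}, the exponential decay of the radius of finite supercritical clusters \cite{Gr}, and a lemma on connectedness of boundaries \cite{Ti}. Each is stated where it is needed. Related work and the origins of the techniques are discussed in the comments that close the sections.

\section{Percolation and Its Density of States}\label{sec:model}

\subsection{Definition and Main Result}

Fix $d\geq2$ and $p\in(p_c,1)$. Each edge of $\Z^d$ is \textbf{open} with probability $p$, independently of the others, and $\omega$ denotes the resulting configuration. The probability that the origin lies in an infinite cluster is $\theta>0$. The \textbf{adjacency operator} $A$ on $\ell^2(\Z^d)$ has entries $A(x,y)=1$ if $\{x,y\}$ is an open edge and $A(x,y)=0$ otherwise. The unit vector at $x$ is written $\one_x$.

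\begin{definition}
The \textbf{density of states} is the probability measure $\mu$ on $[-2d,2d]$ given by $\int f\,d\mu=\EE\langle\one_x,f(A)\one_x\rangle$. It does not depend on $x$. Its absolutely continuous part is denoted by $\mu_{\rm ac}$.
\end{definition}

\begin{example}[Atoms]
Suppose that two isomorphic finite rooted graphs hang by their roots from the same vertex of the infinite cluster. Put an eigenfunction on one copy and its negative on the other. The result is a finitely supported eigenfunction of $A$. So the infinite cluster itself produces atoms of $\mu$.
\end{example}

\begin{theorem}\label{thm:main}
For every $d\geq 2$ and $p\in(p_c,1)$, there is $C<\infty$ such that
\[
\mu_{\rm ac}([2d-\delta,2d])\geq\exp(-C\delta^{-d/2})\qquad\text{for all }\delta\in(0,1].
\]
In particular, $\mu_{\rm ac}\neq0$.
\end{theorem}

The proof is completed in Subsection~\ref{sec:end}.

\begin{remark}
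If there is no infinite cluster, then $\mu$ is carried by the countable set of eigenvalues of finite graphs. So $p_c$ cannot be replaced by a smaller number. The theorem concerns the averaged measure and makes no claim about extended states. In fact, the absolutely continuous mass found below comes from square summable eigenfunctions. Whether $\mu$ also has a singular continuous part is not decided here.
\end{remark}

\subsection{Green Functions}

Write $|x|$ for the supremum norm, $\Lambda(y,L):=\{z\in\Z^d:|z-y|\le L\}$ and $\Lambda(L):=\Lambda(0,L)$. Distances refer to this norm. The symbol $\|\cdot\|$ stands for the $\ell^2$ norm and its operator norm. Constants $c,C>0$, and those implicit in $O(\cdot)$, depend only on $d$ and $p$.

For a finite set $U\subset\Z^d$, let $A_U$ be the restriction of $A$ to $U$. Let $G_U(E):=(E-A_U)^{-1}$, with entries $G_U(E;z,w)$ extended by zero outside $U$. By comparison with the fully open box,
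\begin{equation}\label{eq:top}
\|A_U\|\le 2d\cos\frac{\pi}{2L+2}\le 2d-2L^{-2}\qquad\text{if }U\subset\Lambda(y,L),\ L\ge2.
\end{equation}
For $\|A_U\|<E\le2d$, one has $G_U(E)=\sum_{i\ge0} E^{-i-1}A_U^i$. The entries are then non-negative, increasing in $U$ and decreasing in $E$. Moreover,
\begin{equation}\label{eq:path}
G_U(E;z,w)\ge(2d)^{-i-1}\quad\text{if an open path of length $i$ joins $z$ to $w$ in $U$.}
\end{equation}

Let $Q=\Lambda(y,L)$ and $z\in U\subset Q$. The \textbf{leak} of $(Q,U)$ at $z$ and energy $E$ is
\[
\mathrm{lk}:=2d\sum_{|w-y|=L}|G_U(E;z,w)|.
\]
Suppose that $U=Q\cap D$ with $D$ finite. Every edge from $U$ to $D\setminus U$ starts on the boundary of $Q$. So, whenever the inverses exist, the resolvent identity gives
\begin{gather}
|f(z)|\le \mathrm{lk}\cdot\max_{\Lambda(y,L+1)}|f|+\#U\,\|G_U(E)\|\max_U|(E-A_D)f|\quad\text{for }f\in\mathbb R^D,\label{eq:local}\\
\|G_D(E)\one_z-G_U(E)\one_z\|\le\mathrm{lk}\cdot\|G_D(E)\|.\label{eq:compare}
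\end{gather}

\begin{lemma}\label{lem:lifshitz}
For all finite $U$ and integers $k\ge1$,
\[
\PP[\|A_U\|>2d-1/k]\le C\,\#U\,e^{-ck^{1/3}}.
\]
\end{lemma}

\begin{proof}
Let $H$ be the maximal displacement of a simple random walk on $\Z^d$ in $2k$ steps. The walk uses at least $H$ distinct edges, so $\EE\operatorname{Tr}A_U^{2k}\le\#U(2d)^{2k}\EE p^H$. Cutting time into blocks of length about $k^{2/3}$ shows that $\PP[H\le k^{1/3}]\le Ce^{-ck^{1/3}}$. Thus $\EE p^H\le Ce^{-ck^{1/3}}$. Since $(2d-1/k)^{2k}\ge(2d)^{2k}/2$, Markov's inequality gives the claim.
\end{proof}

\subsection{Switches}

Let $q\geq2$ be an integer, to be fixed in Subsection~\ref{sec:good}.

\begin{definition}
A vertex $b$ is a \textbf{switch} if
\begin{enumerate}[(i)]
\item the edge $\{b,b+e_2\}$ is open;
\item exactly one of the $q$ \textbf{arm edges} $\{b+(i-1)e_1,b+ie_1\}$, $1\le i\le q$, is closed;
\item all other edges incident to the \textbf{arm} $\{b+e_1,\dots,b+qe_1\}$ are closed.
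\end{enumerate}
Its \textbf{state} $s\in\{0,\dots,q-1\}$ is the number of open arm edges before the closed one.
\end{definition}

By (i) and (iii), no switch lies on an arm. It follows that distinct arms are disjoint, and that changing a state does not change the set of switches. Such a change also preserves the number of open edges. Hence, given the set of switches and all edges other than their arm edges, the states are independent and uniform.

For $E\in[3,2d]$, define $v_0(E):=0$ and $v_{s+1}(E):=1/(E-v_s(E))$. One has $v_{s+1}-v_s=v_sv_{s+1}(v_s-v_{s-1})$. Induction gives
\begin{equation}\label{eq:v}
0\le v_s\le\tfrac12,\qquad\Big|\frac{dv_s}{dE}\Big|\le1,\qquad|v_s-v_{s'}|\ge(2d)^{-2q}\quad(0\le s<s'<q).
\end{equation}

\begin{lemma}\label{lem:switch}
Let $Y$ be a set of switches contained, with their arms, in a finite set $U$. Change their states from $s_b$ to $s'_b$, and use primes for the new configuration. Let $E\in[3,2d]$ be such that $G=G_U(E)$ exists, and put $\Delta_b:=v_{s_b'}(E)-v_{s_b}(E)$. Then $G'=G'_U(E)$ exists if and only if the matrix
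\begin{equation}\label{eq:matrix}
\big(1_{\{b=\tilde b\}}-G(b,\tilde b)\Delta_{\tilde b}\big)_{b,\tilde b\in Y}
\end{equation}
is invertible. In that case, for $z,w$ outside the arms of $Y$,
\begin{equation}\label{eq:switch}
G'(z,w)=G(z,w)+\sum_{b\in Y}G(z,b)\Delta_bG'(b,w).
\end{equation}
In particular, if $Y=\{b\}$, $G(b,b)\ne0$ and $1/G(b,b)\neq\Delta_b$, then $G'$ exists and $1/G'(b,b)=1/G(b,b)-\Delta_b$.
\end{lemma}

\begin{proof}
Since $E>2$, the arms can be eliminated from $E-A_U$ by a Schur complement. This subtracts $v_{s_b}(E)$ from the diagonal entry at each $b\in Y$. The two reduced matrices differ by $\sum_b\Delta_b\one_b\one_b^{T}$, and the claims follow from the resolvent identity.
\end{proof}

\subsection{Bibliographical Comments}

The atoms of $\mu$ are studied in \cite{CCFST,Ve}. The continuous part for $d=2$ is Theorem~1.3 of \cite{BSV}, and the problem for general $d$ is Question~1.9 in the arXiv version of that paper. For supercritical Galton--Watson trees, \cite{BCS} shows that the averaged spectral measure has an absolutely continuous part, and also describes where its density is positive. That proof uses Fourier decay of stationary measures for random M\"obius maps, which come from the tree recursion. No earlier proof that $\mu_{\rm ac}\ne0$ on $\Z^d$ with $p<1$ seems to be available. The asymptotics $\mu([2d-\delta,2d])=\exp(-\delta^{-d/2+o(1)})$ can be found in \cite{KM,MS}. They show that the exponent in Theorem~\ref{thm:main} is optimal. Lemma~\ref{lem:lifshitz} is a crude form of such a Lifshitz tail bound.

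\section{Multiscale Analysis at a Fixed Energy}\label{sec:msa}

Since $\mu$ has atoms, resonances are not rare at every energy. This section shows that they are rare outside a small deterministic set of energies, and draws the consequences for Green functions.

\subsection{Good Boxes}\label{sec:good}

Let $\rho\ge1$, and let $M\ge\rho+10$ and $K>q+2$ be integers. Put
\[
L_j:=KM^{j+1}\quad(j\ge-1),\qquad\eta_j:=\exp(-2^jK)\quad(j\ge0),\qquad E_*:=2d-L_0^{-2}.
\]
For $j\ge0$, a \textbf{$j$-box} is a set $\Lambda(y,L_j)$ with $y\in L_{j-1}\Z^d$. Its \textbf{core} is $\Lambda(y,L_j/2)$. The $j$-box whose center is closest to $x$ is denoted by $Q_j(x)$, with a fixed rule for ties. Two points of $K\Z^d$ are \textbf{neighbors} if they differ by some $\pm Ke_i$, and are \textbf{$*$-adjacent} if their distance is $K$. Connected and $*$-connected subsets of $K\Z^d$ are defined accordingly.

A vertex is \textbf{anchored} if an open path without arm edges joins it to a vertex at distance $K$. For $x\in K\Z^d$, let $b(x)$ be the lexicographically first anchored switch in $\Lambda(x,K)$, if there is one. These notions do not depend on the states of the switches.

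\begin{definition}
The $0$-box centered at $x$ is \textbf{good} if
\begin{enumerate}[(i)]
\item $b(x')$ exists for $x'=x$ and for each neighbor $x'$ of $x$;
\item any two anchored vertices of $\Lambda(x,2K)$ are joined by an open path of length at most $\rho K$;
\item $G_{Q_0(x)}(E_*;z,w)\le p^{L_0/4}$ whenever $|z-w|\ge L_0/2$.
\end{enumerate}
Let $E\in\mathbb R$. A $0$-box is \textbf{$E$-good} if it is good. For $j\ge1$, a $j$-box $Q$ is \textbf{$E$-resonant} if $A_U$ has an eigenvalue in $(E-2\eta_j,E+2\eta_j)$ for some rectangle $U\subset Q$. It is \textbf{$E$-good} if it is not $E$-resonant and does not contain two disjoint $(j-1)$-boxes which are not $E$-good.
\end{definition}

Here, a rectangle is a product of intervals. Whether a box is $E$-good depends only on the edges inside it.

\begin{lemma}\label{lem:base}
There is $\rho=\rho(d,p)$ such that, for all fixed $q$ and $M$, the probability that a $0$-box is good tends to one as $K\to\infty$.
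\end{lemma}

\begin{proof}
With positive probability, the origin is a switch in the infinite cluster. Indeed, when $\Lambda(q+2)$ meets this cluster, it suffices to open the edges of its boundary and to prescribe the other edges in it. Such a switch is anchored, because arms are dead ends. So (i) holds with probability tending to one, by the ergodic theorem.

For (ii), two known facts are used. First, the probability that the cluster of a given vertex is finite and reaches distance $K$ is at most $Ce^{-cK}$ \cite[Theorems 8.18 and 8.21]{Gr}. Second, there is $\rho_0=\rho_0(d,p)\geq 1$ such that the probability that $y$ and $z$ are connected, but not by a path of length at most $\rho_0|y-z|$, is at most $Ce^{-c|y-z|}$ \cite[Theorem 1.1]{AP}. So, with probability tending to one, the unique infinite cluster contains all anchored vertices of $\Lambda(x,2K)$ and some $z$ with $3K\le|z-x|\le4K$, and each of the former is joined to $z$ by a path of length at most $6\rho_0K$. Take $\rho:=12\rho_0$.

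A walk from $z$ to $w$ uses at least $|z-w|$ distinct edges. By \eqref{eq:top}, this gives $\EE\, G_{Q_0(x)}(E_*;z,w)\le p^{|z-w|}L_0^2$. Markov's inequality and a union bound yield (iii).
\end{proof}

The parameters are now fixed, in the following order. Take $\rho$ from Lemma~\ref{lem:base}. Choose $a\ge100$ with $e^{a-4}\ge(2d)^{\rho+2}$, and then a multiple $M\geq\rho+10$ of $1000$ with $p^{M/4}\le e^{-2a}$. Put
\[
N:=(3M^2)^d,\quad q:=4dN^2,\quad B:=10d,\quad\beta:=B^5,\quad\pi_j:=\frac{M^{-\beta(j+1)}}{2N^2}.
\]
A $j$-box contains at most $N$ boxes of scale $j-1$. Finally, choose $K$ so large that a $0$-box is good with probability at least $1-\pi_0$, and that $\eta_j\le(10dL_j)^{-d}$ for all $j\ge0$. These choices imply, for every $j$-box $Q$,
\begin{equation}\label{eq:constants}
2d\,\#Q\le\eta_j^{-1},\qquad 12L_j^2\le\eta_j^{-1},\qquad\eta_0^{a-4}\le(2d)^{-\rho K-2}.
\end{equation}

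\begin{lemma}\label{lem:decay}
Let $Q$ be an $E$-good $j$-box and $U\subset Q$ a rectangle. Let $E'\in[E_*,2d]$ satisfy $|E'-E|\le\eta_j$. Then $\|G_U(E')\|\le\eta_j^{-1}$, and the leak of $(Q,U)$ at energy $E'$ is at most $\eta_j^a$ at each $z\in U$ in the core of $Q$.
\end{lemma}

\begin{proof}
For $j=0$, the norm is at most $L_0^2$ by \eqref{eq:top}. By monotonicity, the leak is at most $2d\,\#Q\,p^{L_0/4}\le\eta_0^{2a-1}$.

Let $j\ge1$ and $Q=\Lambda(y,L_j)$. The norm bound holds because $Q$ is not $E$-resonant. The $(j-1)$-boxes in $Q$ which are not $E$-good intersect pairwise. So there is $r\in\{0.6L_j,0.9L_j\}$ such that every $(j-1)$-box whose center $y'$ satisfies $\big||y'-y|-r\big|\le20L_{j-1}$ is $E$-good.

Fix $w\in U$ with $|w-y|=L_j$, and let $f:=G_U(E')\one_w$. Apply \eqref{eq:local} three times, with $D=U$, the boxes $Q_{j-1}(\cdot)$ and the induction hypothesis. This gives $|f|\le\eta_{j-1}^{3a}\eta_j^{-1}$ on the spheres of radii $r$ and $r+1$ around $y$. Let $f_0$ equal $f$ on $\Lambda(y,r)$ and zero elsewhere. Then $(E'-A_U)f_0$ is supported on these two spheres and is bounded by $2d\,\eta_{j-1}^{3a}\eta_j^{-1}$. Therefore
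\[
|f(z)|\le\|f_0\|\le 2d\,\#Q\,\eta_{j-1}^{3a}\eta_j^{-2}.
\]
Sum over $w$ and use $\eta_j=\eta_{j-1}^2$. The leak is at most $\eta_j^{3a/2-4}\le\eta_j^a$.
\end{proof}

\begin{lemma}[Exceptional Energies]\label{lem:exceptional}
There are deterministic sets $Z_j\subset\mathbb R$, $j\ge1$, with the following properties.
\begin{enumerate}[(i)]
\item $Z_j$ is a union of at most $CL_j^{3d+\beta}$ closed intervals of length $8\eta_j$. If $E$ is the center of one of them, then a $j$-box is $E$-resonant with probability greater than $\pi_j/2$.
\item If $E\notin Z_1\cup\dots\cup Z_j$, then a $j$-box is $E$-good with probability at least $1-\pi_j$.
\end{enumerate}
\end{lemma}

An energy as in (ii) is called \textbf{$j$-admissible}.

\begin{proof}
Consider the energies at which a $j$-box is resonant with probability greater than $\pi_j/2$. The rectangles in a $j$-box have at most $(3L_j)^{3d}$ eigenvalues in total. So a $4\eta_j$-separated set of such energies has at most $2(3L_j)^{3d}/\pi_j$ elements. Take a maximal one, and let $Z_j$ be its closed $4\eta_j$-neighborhood. Then (i) holds. Disjoint boxes are independent, so (ii) follows by induction from $\pi_j/2+N^2\pi_{j-1}^2\le\pi_j$.
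\end{proof}

\subsection{Trees of Boxes}

\begin{definition}
A \textbf{$j$-tree} consists of a $j$-box, called its \textbf{root}, and, if $j\ge1$, of two $(j-1)$-trees whose roots are disjoint and lie in the core of this box. Its \textbf{leaves} are the centers of its $2^j$ boxes of scale $0$. The tree is \textbf{$E$-good} if all its boxes are.
\end{definition}

There are at most $(N^2)^{2^j}$ trees with a given $j$-box as root. It is important that $N$ does not depend on $K$, and that it was fixed before $q$.

\begin{lemma}\label{lem:tree}
Let $\Gamma\subset K\Z^d$ be $*$-connected with diameter at least $L_j$, and let $x\in\Gamma$. If $Q_j(x)$ is $E$-good, then it is the root of an $E$-good $j$-tree with all leaves in $\Gamma$.
\end{lemma}

\begin{proof}
This is clear for $j=0$. For $j\ge1$, the set $\Gamma$ contains points $x_i$ at distance $10iL_{j-1}$ from $x$, for $i=1,2,3$. The boxes $Q_{j-1}(x_i)$ are pairwise disjoint and lie in the core of $Q_j(x)$. At least two of them are $E$-good, and the induction hypothesis applies to these.
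\end{proof}

\begin{lemma}\label{lem:decouple}
Consider an $E$-good $j$-tree whose root lies in a finite set $D$. Let $E'\in[E_*,2d]$ satisfy $|E'-E|\le\eta_j$ and $\|G_D(E')\|\le\eta_j^{-3}$. Then, for each leaf $x$ and all $z,w\in\Lambda(x,2K)$,
\[
|G_D(E';z,w)-G_{Q_0(x)}(E';z,w)|+\sum_{\text{leaves }\tilde x\ne x}|G_D(E';z,b(\tilde x))|\le\eta_0^{a-4}.
\]
\end{lemma}

\begin{proof}
Let $Q^0\subset\dots\subset Q^j$ be the boxes of the tree containing $x$, and put $Q^{j+1}:=D$. The point $z$ lies in the cores of $Q^0,\dots,Q^j$. Apply \eqref{eq:compare} and Lemma~\ref{lem:decay} to consecutive sets in this chain. For $i\le j$, one gets
\[
\|G_D(E')\one_z-G_{Q^i}(E')\one_z\|\le\sum_{l\ge i}\eta_l^{a-3}\le2\eta_i^{a-3}.
\]
For $i<j$, there are $2^i$ leaves $\tilde x$ in $Q^{i+1}\setminus Q^i$, and they satisfy $b(\tilde x)\notin Q^i$. So the quantity to be estimated is at most $2\eta_0^{a-3}+\sum_i2^{i+1}\eta_i^{a-3}\le\eta_0^{a-4}$.
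\end{proof}

\subsection{Bibliographical Comments}

Multiscale analysis is due to Fr\"ohlich and Spencer \cite{FS}. Lemmas~\ref{lem:decay} and~\ref{lem:exceptional} follow its fixed-energy version \cite{Sp}, with the Wegner estimate replaced by the removal of the sets $Z_j$. The embedding of binary trees into paths, with bounded entropy per leaf, is a technique of Sznitman \cite{Sz}. It is used here in a form close to that of R\'ath \cite{Ra}.

\section{The Eigenvalue of a Well}\label{sec:well}

\subsection{Construction}

Let $k$ be an integer. From now on, all statements are made for $k$ sufficiently large in terms of $d$ and $p$, uniformly in the index $n$ introduced next.

For $n\ge-3$, put $R_n:=k^{B^{n+4}}$ and $T_n:=R_n^{1/2}$. These are integers, and $R_{n+1}=R_n^B$. For $n\ge0$, let $j_n$ be the largest $j$ with $L_j\le R_{n-3}$, and put $\ell_n:=L_{j_n}$ and $\eps_n:=\eta_{j_n}$. With $\alpha:=\log2/\log M$,
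\begin{equation}\label{eq:scales}
R_{n-3}/M<\ell_n\le R_{n-3},\qquad\exp(-R_{n-3})\le\eps_n\le\exp(-cR_{n-3}^\alpha).
\end{equation}
In particular, $\eps_n$ and $2^{-2^{j_n}}$ are smaller than any fixed negative power of $R_n$.

The \textbf{well} is the cube $W:=\Lambda(k)$. Put $D_n:=\Lambda(R_n)\setminus W$. Consider the last exit from $W$ of an infinite self-avoiding open path from the origin. A union bound provides deterministic adjacent vertices $w_0\in W$ and $o\notin W$ such that
\begin{equation}\label{eq:o}
\PP[o\text{ is joined to infinity in }\Z^d\setminus W]\ge\theta(2k+3)^{-d}.
\end{equation}
At the end of the proof, the well will be made fully open and attached to the rest of the graph by the single edge $\{w_0,o\}$. The events and random variables constructed in this subsection do not depend on the edges incident to $W$.

Let $\bar A$ be the adjacency operator of the full lattice. The top eigenvalue of $\bar A_W$ is $\lambda_W:=2d\cos(\pi/(2k+2))$, and $\lambda_W\ge2d-1/(2k)\ge E_*$. Let $\iota$ be the indicator of the vertices of $W$ adjacent to $w_0$. For $E$ in $I:=[\lambda_W+k^{-4d},2d]$, define
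\[
g(E):=E-\langle\iota,(E-\bar A_{W\setminus\{w_0\}})^{-1}\iota\rangle,\qquad h_n(E):=g(E)-G_{D_n}(E;o,o).
\]
The function $h_n$ is the Schur complement at $w_0$ for the graph made of $D_n$ and the attached well. With dots for derivatives in $E$, one has on $I$
\begin{equation}\label{eq:h}
1\le\dot g\le k^{9d},\qquad|\ddot g|\le k^{13d},\qquad\dot h_n=\dot g+\|G_{D_n}\one_o\|^2\ge1.
\end{equation}

\begin{definition}
Put $J_0:=J_1:=I$. For $n\ge2$, put $J_n:=\{E\in I:|E-\lambda_{n-2}|\le\eps_n^a\}$ if $\lambda_{n-2}$ is defined. Suppose that $J_n$ is defined, contains no eigenvalue of $A_{D_n}$, and contains a zero of $h_n$. This zero is unique and is denoted by $\lambda_n$. In this case, put $\psi_n:=G_{D_n}(\lambda_n)\one_o$. Otherwise, $\lambda_n$ and $\psi_n$ are undefined.
\end{definition}

Note that $\lambda_n$ and $\psi_n$ depend only on the edges in $D_n$. Fix an integer $\tau\geq1$ such that
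\begin{equation}\label{eq:tau}
e^{-\tau}\big(2(2d)^{2q}+L_0^2+1\big)\le(2d)^{-\rho K-2}.
\end{equation}

\begin{definition}
A point $x\in K\Z^d$ is a \textbf{cliff} of $\psi_n$ if it has a neighbor $x'$ such that $b(x)$ and $b(x')$ exist and
\begin{equation}\label{eq:cliff}
|\psi_n(b(x'))|<e^{-\tau}|\psi_n(b(x))|.
\end{equation}
\end{definition}

The construction takes place on a decreasing sequence of events $\cG_n$. Let $\cG_0$ be the event that $o$ is joined to infinity in $\Z^d\setminus W$ and $\|A_{D_0}\|\le2d-1/k$. Let $\cG_1$ be the event that, in addition, $\|A_{\Lambda(2R_1)\setminus W}\|\le2d-1/k$. For $n\ge2$, consider the following events. Each of them includes that the quantities it mentions are defined.
\begin{itemize}
\item[$\cA_n$:] The energy $\lambda_{n-2}$ is $j_n$-admissible.
\item[$\cB_n$:] All $j_n$-boxes centered in $\{2R_{n-2}\le|y|\le2R_n\}$ are $\lambda_{n-2}$-good.
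\item[$\cU_n$:] Each $\lambda_{n-2}$-good $j_n$-tree with root centered in $\{5R_{n-2}\le|y|\le R_n/2\}$ has a leaf which is not a cliff of $\psi_n$.
\end{itemize}
Put
\[
\cG_n^-:=\cG_{n-1}\cap\cA_n\cap\cB_n,\qquad\cG_n:=\cG_n^-\cap\cU_n.
\]
For $n=0,1$, put $\cG_n^-:=\cG_n$, and let $\cA_n$ be the sure event.

\begin{proposition}\label{prop:estimates}
On $\cG_n^-$, the number $\lambda_n$ is defined and lies at distance at least $R_0^{-2}$ from the endpoints of $I$. For all $E\in J_n$,
\begin{equation}\label{eq:bounds}
\|G_{D_n}(E)\|\le\eps_n^{-3},\qquad|G_{D_n}(E;o,z)|\le\exp(-|z|^{0.8})\quad\text{if }|z|\ge R_{n-2}.
\end{equation}
Moreover, $\|\psi_n\|\le3k$ and, if $n\ge1$,
\begin{equation}\label{eq:cauchy}
|\lambda_n-\lambda_{n-1}|+\|\psi_n-\psi_{n-1}\|\le\exp(-R_{n-1}^{0.6}).
\end{equation}
\end{proposition}

\begin{proof}
The proof is by induction on $n$. Let $E\in J_n$ and $z\in D_n$. If $R_{m-1}<|z|\le R_m$ with $2\le m\le n$, take $Q:=Q_{j_m}(z)$. This box is $\lambda_{m-2}$-good, and $Q\cap D_n$ is a rectangle. The earlier cases of \eqref{eq:cauchy} give $|E-\lambda_{m-2}|\le\eps_m$, so Lemma~\ref{lem:decay} applies. If $|z|\le R_1$, take $Q:=\Lambda(z,k^2)$. Then $\|A_{Q\cap D_n}\|\le2d-1/k$, so $\|G_{Q\cap D_n}(E)\|\le2k$. In addition, the power series bounds each entry in the leak by $2k(1-1/(4dk))^{k^2}$.

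In both cases the leak at $z$ is at most $1/2$, and \eqref{eq:local} gives, for all $f$ on $D_n$,
\[
|f(z)|\le\tfrac12\max_{\Lambda(z,2\ell_n)}|f|+\eps_n^{-2}\max_{\Lambda(z,2\ell_n)}|(E-A_{D_n})f|.
\]
Hence $G_{D_n}(E)$ exists and has norm at most $2\eps_n^{-2}$ on $\ell^\infty$. Being symmetric, it obeys the same bound on $\ell^2$. For $f=G_{D_n}(E)\one_o$, the inequality can be iterated $\lfloor(|z-o|-1)/(2\ell_n)\rfloor$ times without its last term. If $|z|\ge R_{n-2}$, then $\ell_n$ and $\log(1/\eps_n)$ are at most $|z|^{0.05}$. This proves \eqref{eq:bounds}.

Let $n=0$, and let $\lambda$ be the top eigenvalue of the graph made of $D_0$ and the attached well. The normalized top eigenvector $\Phi$ of $\bar A_W$ is a product of cosines, and $\Phi(w_0)^2\ge(k+1)^{-3d}$. The variational principle on the span of $\Phi$ and $\one_o$ gives $\lambda\ge\lambda_W+\Phi(w_0)^2/(2d)$. Together with \eqref{eq:top}, this shows that $\lambda\in I$, at distance at least $2R_0^{-2}$ from the endpoints. By the Schur complement formula, $h_0(\lambda)=0$. So $\lambda_0=\lambda$ and $\|\psi_0\|\le2k$.

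Let $n\ge1$. By \eqref{eq:scales} and the induction hypothesis, $J_n$ contains the interval of radius $\exp(-R_{n-1}^{0.7})$ around $\lambda_{n-1}$. The vector $(\lambda_{n-1}-A_{D_n})\psi_{n-1}-\one_o$ involves only the values of $\psi_{n-1}$ on the sphere of radius $R_{n-1}$. So \eqref{eq:bounds} for $n-1$ and $n$ gives
\[
|h_n(\lambda_{n-1})|\le\|G_{D_n}(\lambda_{n-1})\one_o-\psi_{n-1}\|\le\exp(-R_{n-1}^{0.7}).
\]
Since $\dot h_n\ge1$, the zero $\lambda_n$ exists within this distance of $\lambda_{n-1}$. Since $\|\dot G_{D_n}\|\le\eps_n^{-6}$ on $J_n$, \eqref{eq:cauchy} follows. Summing \eqref{eq:cauchy} gives the two remaining claims.
\end{proof}

\subsection{Absence of Long Cliffs}

The next proposition takes the place of unique continuation. Its proof shows that at most one assignment of states to the switches of a tree can produce a prescribed family of cliffs.

\begin{proposition}\label{prop:cliff}
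For $n\geq2$, one has $\PP[\cG_n^-\setminus\cU_n]\le(3R_n)^d\,2^{-2^{j_n}}$.
\end{proposition}

\begin{proof}
Write $j:=j_n$. Fix a $j$-tree with root centered in $\{5R_{n-2}\le|y|\le R_n/2\}$, and fix a neighbor $x'$ of each leaf $x$. Let $\mathcal E$ be the event that $\cG_n^-$ holds, the tree is $\lambda_{n-2}$-good, and \eqref{eq:cliff} holds for all these pairs. It suffices to show that
\begin{equation}\label{eq:unique}
\PP[\mathcal E]\le q^{-2^j}.
\end{equation}
Indeed, there are at most $(3R_n)^d(2dN^2)^{2^j}$ choices of the tree and the neighbors, and $q=4dN^2$.

Given the set of switches and all edges other than the arm edges of the $2^j$ switches $b(x)$, the states of these switches are independent and uniform. So \eqref{eq:unique} holds if no two distinct configurations $\omega,\omega'\in\mathcal E$ differ only in these states. Suppose that there are two such configurations. They have the same $\lambda_{n-2}$, and hence the same $J_n$. Write $\lambda,\psi$ and $\lambda',\psi'$ for their values of $\lambda_n,\psi_n$. All Green functions below, and $h_n$, refer to $\omega$.

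Apply \eqref{eq:switch} at the energy $\lambda'$. For $z$ outside the modified arms,
\begin{equation}\label{eq:sources}
\psi'(z)=G_{D_n}(\lambda';z,o)+\sum_{\text{leaves }x}G_{D_n}(\lambda';z,b(x))\,\sigma_x,
\end{equation}
where $\sigma_x:=\Delta_{b(x)}\psi'(b(x))$. Choose a leaf $x$ which maximizes $|\sigma_x|$, and put $\sigma:=|\sigma_x|$, $b:=b(x)$ and $\tilde b:=b(x')$. By \eqref{eq:cliff}, $\psi'$ does not vanish at the switch of any leaf. Since some state differs, \eqref{eq:v} gives $\sigma>0$.

First take $z=o$ in \eqref{eq:sources}. Since $\psi'(o)=g(\lambda')$, \eqref{eq:h} and \eqref{eq:bounds} give
\[
|\lambda'-\lambda|\le|h_n(\lambda')|\le2^j\sigma\exp(-R_{n-2}^{0.8}).
\]
Therefore $\|G_{D_n}(\lambda')\one_o-\psi\|\le\eps_n^{-6}|\lambda'-\lambda|\le\sigma\eta_0^{a-4}$.

Next take $z\in\{b,\tilde b\}$. By Lemma~\ref{lem:decouple} and \eqref{eq:constants},
\begin{equation}\label{eq:difference}
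\big|\psi'(z)-\psi(z)-G_{Q_0(x)}(\lambda';z,b)\sigma_x\big|\le2\sigma(2d)^{-\rho K-2}.
\end{equation}
The box $Q_0(x)$ is good, so \eqref{eq:path} gives $G_{Q_0(x)}(\lambda';\tilde b,b)\ge(2d)^{-\rho K-1}$. Thus
\begin{equation}\label{eq:large}
|\psi'(\tilde b)-\psi(\tilde b)|\ge\sigma(2d)^{-\rho K-2}.
\end{equation}
On the other hand, $|\psi'(b)|\le(2d)^{2q}\sigma$ by \eqref{eq:v}. By \eqref{eq:difference} and \eqref{eq:top}, it follows that $|\psi(b)|\le((2d)^{2q}+L_0^2+1)\sigma$. Both configurations satisfy \eqref{eq:cliff}. So \eqref{eq:tau} yields
\[
|\psi'(\tilde b)|+|\psi(\tilde b)|<e^{-\tau}\big(|\psi'(b)|+|\psi(b)|\big)\le\sigma(2d)^{-\rho K-2},
\]
which contradicts \eqref{eq:large}.
\end{proof}

\begin{corollary}\label{cor:step}
For $n\ge1$, one has $\PP[(\cG_{n-1}\cap\cA_n)\setminus\cG_n]\le R_{n+1}^{-2}$.
\end{corollary}

\begin{proof}
For $n=1$, use Lemma~\ref{lem:lifshitz}. For $n\ge2$, the boxes in $\cB_n$ are disjoint from $\Lambda(R_{n-2})$, so their edges are independent of $\lambda_{n-2}$. By Lemma~\ref{lem:exceptional} and the choice $\beta=B^5$,
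\[
\PP[\cA_n\setminus\cB_n]\le(5R_n)^d\pi_{j_n}\le CR_n^dR_{n-3}^{-\beta}\le R_{n+1}^{-3}.
\]
Adding the bound of Proposition~\ref{prop:cliff} gives the claim.
\end{proof}

\subsection{Level Sets}

\begin{proposition}\label{prop:levels}
Let $n\ge2$, and let $t\in[T_{n-1},T_n]$ be an integer. On $\cG_n$, there are at least $R_{n-2}/(2\ell_n)$ points $x'\in K\Z^d$, at mutual distances greater than $10\ell_n$, such that
\begin{enumerate}[(i)]
\item $6R_{n-2}\le|x'|\le R_n/2$;
\item $x'$ is a neighbor of a leaf of a $\lambda_{n-2}$-good $j_n$-tree with root in $D_n$;
\item $e^{-t-\tau}\le|\psi_n(b(x'))|<e^{-t}$.
\end{enumerate}
\end{proposition}

The proof uses the following fact. \emph{If $X\subset\Z^d$ is finite and connected, then the points of $X$ adjacent to the infinite component of $\Z^d\setminus X$ form a $*$-connected set.} Indeed, the edges from $X$ to this component form a minimal cut, and unit squares generate the cycle space. By \cite[Lemma 1]{Ti}, for any partition of such a cut into two non-empty parts, some unit square meets both parts.

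\begin{proof}[Proof of Proposition~\ref{prop:levels}]
For $n\ge1$ and on $\cG_n$, call $x\in K\Z^d$ \textbf{$t$-high} if $|x|\le R_0$, or $Q_0(x)$ is not good, or $|\psi_n(b(x))|\ge e^{-t}$. Let $X_n(t)$ be the connected component of the origin among the $t$-high points. The proposition is proved by induction, together with the statement
\begin{equation}\label{eq:reach}
X_n(T_n-1)\text{ contains a point of norm at least }20R_{n-1}.
\end{equation}

Let $n=1$. Take an infinite self-avoiding open path from $o$ in $\Z^d\setminus W$. It uses no arm edge after its first $q$ steps. Follow it until it first reaches norm $21R_0$, and round each of its vertices $y$ down to a point $x\in K\Z^d$. The rounded points form a connected set. Suppose that $|x|>R_0$ and $Q_0(x)$ is good. Then $y$ is anchored, so it is joined to $b(x)$ within $Q_0(x)$. Hence $o$ is joined to $b(x)$ in $\Lambda(22R_0)\setminus W$. Since $\lambda_1>\|A_{D_1}\|$ and $T_1=R_0^{5d}$, \eqref{eq:path} gives
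\[
\psi_1(b(x))\ge(2d)^{-(45R_0)^d}\ge e^{1-T_1}.
\]
So all rounded points are $(T_1-1)$-high, which proves \eqref{eq:reach} for $n=1$.

Let $n\ge2$, $t\in[T_{n-1},T_n]$ and $X:=X_n(t)$. By \eqref{eq:cauchy}, $X$ contains $X_{n-1}(T_{n-1}-1)$, and so it reaches norm $20R_{n-2}$. Also, $X\subset\Lambda(R_n/3)$. Otherwise, $X$ contains a connected set of diameter at least $\ell_n$ in $\{R_n/4\le|x|\le R_n/3\}$. By $\cB_n$ and Lemma~\ref{lem:tree}, this set contains the center $x$ of a good $0$-box. Then $|\psi_n(b(x))|\ge e^{-T_n}$, contrary to \eqref{eq:bounds}.

Let $\Gamma$ be the set of points of $X$ with a neighbor in the infinite component of $K\Z^d\setminus X$. It is $*$-connected, and it contains the extreme points of $X$ in each coordinate direction. In particular, it contains a point $x_0$ with $|x_0|\ge20R_{n-2}$, and a point at distance at least $20R_{n-2}$ from $x_0$. Let $\Gamma'$ be the $*$-component of $x_0$ in $\Gamma\cap\Lambda(x_0,10R_{n-2})$. It lies in $\{10R_{n-2}\le|x|\le R_n/3\}$. For each integer $0\le i\le R_{n-2}/(2\ell_n)$, it contains a point $x_i$ at distance $20i\ell_n$ from $x_0$.

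By $\cB_n$ and Lemma~\ref{lem:tree}, $Q_{j_n}(x_i)$ is the root of a $\lambda_{n-2}$-good tree with leaves in $\Gamma'$. By $\cU_n$, some leaf $x$ is not a cliff. This leaf is $t$-high and its $0$-box is good, so $|\psi_n(b(x))|\ge e^{-t}$. It has a neighbor $x'\notin X$, which is not $t$-high. This neighbor satisfies (i)--(iii) and lies within distance $\ell_n$ of $x_i$. This provides the required points.

Each such $x'$ belongs to $X_n(t+\tau)\setminus X_n(t)$. Letting $t$ increase in steps of $\tau$, one obtains
\[
\#X_n(T_n-1)\ge\frac{T_n}{2\tau}=\frac{R_{n-1}^{5d}}{2\tau}>(41R_{n-1})^d.
\]
This implies \eqref{eq:reach} and completes the induction.
\end{proof}

\subsection{Bibliographical Comments}

For Bernoulli potentials, lower bounds on eigenfunctions are used to move eigenvalues in \cite{BK,DS,LZ,LLZ}. Resampling is used in \cite{GN} to bound the boundary of the support of an eigenfunction. In those works all couplings between adjacent sites are present, so solutions can be propagated across the lattice or the continuum. This is impossible on a percolation cluster. Proposition~\ref{prop:cliff} relies instead on the positivity of local Green functions near the spectral edge, and it appears to be new. Imbrie \cite{Im} follows eigenvalues through successive scales for potentials with a large number of possible values. Switches play the role of such potentials here.

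\section{Absolute Continuity}\label{sec:ac}

\subsection{Smoothing by Switches}

Let $\nu_n$ be the law of $\lambda_n$ restricted to $\cG_n$, that is, $\nu_n(\cdot):=\PP[\cG_n,\ \lambda_n\in\cdot\,]$. Put $C_1:=2(4d+1)^2L_0^2$ and $\kappa:=1/(15C_1)$. Fix a real even Schwartz function $\varphi$ whose Fourier transform $\int e^{-i\xi x}\varphi(x)\,dx$ equals one on $[-\kappa,\kappa]$ and vanishes outside $[-2\kappa,2\kappa]$. Put $\varphi_t(x):=e^{2t}\varphi(e^{2t}x)$.

\begin{proposition}[Smoothing]\label{prop:smooth}
For $n\ge2$,
\[
\|\nu_n*(\varphi_{T_n}-\varphi_{T_{n-1}})\|_{L^1}\le1/R_n.
\]
\end{proposition}

Some notation and two lemmas precede the proof. Fix $n\ge2$ and an integer $t\in[T_{n-1},T_n)$. Write
\[
r:=e^{-t},\qquad\eps:=\eps_n,\qquad\ell:=\ell_n,\qquad\hat\lambda:=\lambda_{n-2},
\]
and note that $r\le\eps^{200}$. Let $\cI:=\cG_{n-2}\cap\cA_{n-1}\cap\cA_n$. This event contains $\cG_n$, and Corollary~\ref{cor:step} gives
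\begin{equation}\label{eq:I}
\PP[\cI\setminus\cG_n]\le2R_n^{-2}.
\end{equation}
It is determined by the edges in $\Lambda(3R_{n-2})$ and by whether $o$ is joined to infinity in $\Z^d\setminus W$. So neither $\cI$ nor $\hat\lambda$ is affected by changing states of switches outside $\Lambda(5R_{n-2})$.

Let $V:=\{x\in K\Z^d:6R_{n-2}\le|x|\le R_n/2\}$, so that $\#V\le\eps^{-1}$. On $\cI$, call $x\in V$ \textbf{usable} if $b(x)$ exists and, for each state $s$ given to $b(x)$ with all other edges unchanged, the number
\[
\gamma_x(s):=G_{Q_{j_n}(x)}(\hat\lambda;b(x),b(x))
\]
is defined and belongs to $[1/(4d),2L_0^2]$. If $x$ is usable and $\lambda_n$ is defined, put
\[
u_x:=\psi_n(b(x))/\gamma_x(s_x),
\]
where $s_x$ is the actual state of $b(x)$. The normalization makes $u_x$ almost independent of this state.

A set $S\subset V$ is \textbf{sparse} if its points are at mutual distances greater than $4\ell$. For $x$ in a sparse set $S$, neither the usability of $x$ nor the function $\gamma_x$ depends on the states of the switches $b(\tilde x)$, $\tilde x\in S$. Given such a set and $\zeta\in[4d,4d+1]$, let
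\[
Y=Y(\omega):=\{x\in S:x\text{ is usable and }|u_x|\le\zeta r\}.
\]
Let $\cG^*$ be the event that $\cG_n$ holds and
\begin{enumerate}[(a)]
\item no usable $x\in S$ satisfies $\big||u_x|-\zeta r\big|\le\eps r$;
\item at least $T_{n-2}$ points $x\in Y$ satisfy $|u_x|\ge re^{-\tau}/(2L_0^2)$.
\end{enumerate}

\begin{lemma}\label{lem:select}
There are a deterministic sparse set $S$ and a deterministic $\zeta$ such that $\PP[\cI\setminus\cG^*]\le3R_n^{-2}$.
\end{lemma}

\begin{proof}
Fix $\omega\in\cG_n$. The first step is to check that each point $x'$ given by Proposition~\ref{prop:levels} is usable. Let $x$ be the neighboring leaf, and put $b:=b(x')$. By Lemma~\ref{lem:decouple}, $G_{Q_0(x)}(\hat\lambda;b,b)$ is within $\eta_0^{a-4}$ of $G_{D_n}(\hat\lambda;b,b)$. The same holds for $\gamma_{x'}(s_{x'})$, by $\cB_n$, Lemma~\ref{lem:decay} and \eqref{eq:compare}. By \eqref{eq:top} and \eqref{eq:path},
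\[
L_0^{-2}\le1/G_{Q_0(x)}(\hat\lambda;b,b)\le2d
\]
in every state of $b$. In the actual state, this reciprocal therefore differs from $1/\gamma_{x'}(s_{x'})$ by at most $16d^2\eta_0^{a-4}\le L_0^{-2}/2$. By Lemma~\ref{lem:switch}, a change of state shifts both reciprocals by the same amount. So $\gamma_{x'}(s)$ is defined and $1/\gamma_{x'}(s)\in[L_0^{-2}/2,4d]$ for all $s$. Thus $x'$ is usable, and
\[
re^{-\tau}/(2L_0^2)\le|u_{x'}|\le4dr.
\]

Now choose $S$ and $\zeta$ at random, independently of $\omega$. Take $\zeta$ uniform. Then (a) fails with probability at most $2\eps\,\#V$. Mark the points of $V$ independently with probability $(9\ell)^{-d}$, and let $S$ consist of the marked points with no other mark within distance $4\ell$. The points of Proposition~\ref{prop:levels} belong to $S$ independently, each with probability at least $(9\ell)^{-d}/2$. Since $\ell\le R_{n-2}^{1/(10d)}$, the expected number of them in $S$ is at least $R_{n-2}^{0.8}$. By Chernoff's bound, (b) fails with probability at most $e^{-T_{n-2}}$.

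The two failure probabilities add up to at most $R_n^{-2}$. Fubini's theorem and \eqref{eq:I} give the claim.
\end{proof}

Fix $S$ and $\zeta$ as in Lemma~\ref{lem:select}.

\begin{lemma}[Linear Response]\label{lem:linear}
Let $\omega\in\cG^*$. Let $\omega'$ be obtained by giving arbitrary states $s_x'$ to the switches $b(x)$, $x\in Y(\omega)$. Then $\lambda_n(\omega')$ is defined, $Y(\omega')=Y(\omega)$, and
\begin{equation}\label{eq:linear}
\lambda_n(\omega')=\lambda_n+\frac1{\dot h_n(\lambda_n)}\sum_{x\in Y}u_x^2\big(\gamma_x(s'_x)-\gamma_x(s_x)\big)+O(\eps r^2),
\end{equation}
where the unprimed quantities refer to $\omega$.
\end{lemma}

\begin{proof}
Let $E\in J_n$, and let $x,\tilde x\in S$ be usable. The box $Q_{j_n}(x)$ is $\hat\lambda$-good, has $b(x)$ in its core, and does not contain $b(\tilde x)$ if $\tilde x\ne x$. Also, $\|G_{D_n}(E)-G_{D_n}(\hat\lambda)\|\le\eps^{a-6}$. So \eqref{eq:compare} and Lemma~\ref{lem:decay} give
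\begin{equation}\label{eq:diagonal}
G_{D_n}(E;b(x),b(\tilde x))=\gamma_x(s_x)1_{\{x=\tilde x\}}+O(\eps^{50}).
\end{equation}
For $x\in Y$, apply Lemma~\ref{lem:switch} in $Q_{j_n}(x)$ at the energy $\hat\lambda$, and then use \eqref{eq:v}. At the energy $E$, this gives
\[
\Delta_{b(x)}=\frac1{\gamma_x(s_x)}-\frac1{\gamma_x(s'_x)}+O(\eps^{50}).
\]
Therefore the matrix \eqref{eq:matrix} for $U=D_n$ is diagonal with entries $\gamma_x(s_x)/\gamma_x(s'_x)$, up to an error of norm $O(\eps^{49})$ on $\ell^\infty$. It is thus invertible. Hence $A_{D_n}(\omega')$ has no eigenvalue in $J_n$, and this interval is the same for $\omega$ and $\omega'$.

Now let $|E-\lambda_n|\le r^{3/2}$, which implies $E\in J_n$. Let $f$ and $f'$ be the vectors $G_{D_n}(E)\one_o$ for $\omega$ and $\omega'$. One has $\|f-\psi_n\|\le r^{3/2}\eps^{-6}\le r\eps^{50}$, and $|u_x|=O(r)$ on $Y$. Solve \eqref{eq:switch} on the switches of $Y$, and then use it at the other usable switches. By \eqref{eq:diagonal},
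\begin{equation}\label{eq:response}
f'(b(x))=u_x\gamma_x(s'_x)+O(r\eps^{49})\qquad\text{for all usable }x\in S,
\end{equation}
where $s'_x:=s_x$ for $x\notin Y$. Then \eqref{eq:switch} at $z=w=o$ gives $f'(o)-f(o)=\Sigma+O(r^2\eps^{48})$, where $\Sigma$ is the sum in \eqref{eq:linear}. Since $|\ddot h_n|\le k^{13d}+2\eps^{-9}\le\eps^{-10}$ on $J_n$, Taylor's formula yields
\[
g(E)-f'(o)=\dot h_n(\lambda_n)(E-\lambda_n)-\Sigma+O(r^2\eps^{48}).
\]
The left side is the function $h_n$ of $\omega'$. Since $|\Sigma|\le Cr^2/\eps\le r^{3/2}/2$, it changes sign on the interval under consideration. So $\lambda_n(\omega')$ is defined and satisfies \eqref{eq:linear}.

Finally, take $E=\lambda_n(\omega')$ in \eqref{eq:response}. For each usable $x\in S$, this gives $u_x(\omega')=u_x+O(r\eps^{49})$. By (a), $Y(\omega')=Y(\omega)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
It suffices to show, for each $t$ as above, that
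\begin{equation}\label{eq:onelevel}
\|\nu_n*(\varphi_{t+1}-\varphi_t)\|_{L^1}\le CR_n^{-2},
\end{equation}
because there are at most $R_n^{1/2}$ values of $t$.

The \textbf{class} of $\omega\in\cG^*$ is the set of configurations $\omega'$ considered in Lemma~\ref{lem:linear}. The set $Y$ is constant on each class. So two classes are equal or disjoint. Let $\cS$ be their union. On $\cS$ and given the class, the states $s'_x$, $x\in Y$, are independent and uniform.

Both $\cS$ and $\cG_n$ contain $\cG^*$ and are contained in $\cI$. By Lemma~\ref{lem:select}, $\nu_n$ is within $3R_n^{-2}$ in total variation of the law of $\lambda_n$ restricted to $\cS$. It is therefore enough to prove \eqref{eq:onelevel} for the law of $\lambda_n$ on a single class, with representative $\omega\in\cG^*$.

Rescale the energy axis by $r^{-2}$. The kernel becomes $\chi:=\varphi_1-\varphi_0$, whose Fourier transform is supported in $\{\kappa\le|\xi|\le15\kappa\}$. By \eqref{eq:linear}, the rescaled eigenvalue equals a constant plus
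\[
\sum_{x\in Y}F_x(s'_x)+O(\eps),\qquad F_x(s):=\frac{u_x^2\gamma_x(s)}{r^2\,\dot h_n(\lambda_n)}\in[0,C_1].
\]
Removing the error term changes the convolution with $\chi$ by $O(\eps)$ in $L^1$. Adding independent summands cannot increase its $L^1$ norm. So it remains to bound $\|\varrho*\chi\|_{L^1}$, where $\varrho$ is the law of the sum over $m:=T_{n-2}$ of the points provided by (b).

One has $\gamma_x(1)-\gamma_x(0)=\gamma_x(0)\gamma_x(1)/\hat\lambda\ge c$. Also, $\dot h_n(\lambda_n)\le k^{10d}$, by \eqref{eq:h} and Proposition~\ref{prop:estimates}. So each of these $m$ points satisfies
\[
ck^{-10d}\le|\xi|\,\big(F_x(1)-F_x(0)\big)\le1\qquad\text{for }\kappa\le|\xi|\le15\kappa.
\]
For such $\xi$, the characteristic function of $F_x(s_x')$ has modulus at most $1-ck^{-20d}$. Since $k^{20d}\le\sqrt m$, Fourier inversion gives $\|\varrho*\chi\|_\infty\le Ce^{-c\sqrt m}$. The measure $\varrho$ is supported in $[0,C_1m]$, and $\chi$ is a Schwartz function. So the integral of $|\varrho*\chi|$ outside the interval of radius $\exp(m^{1/4})$ around zero is at most $C\exp(-m^{1/4})$. Altogether,
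\[
\|\varrho*\chi\|_{L^1}\le C\exp(-m^{1/4})\le R_n^{-2}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:avoid}
Let $n\ge2$. If $Z$ is a union of at most $e^{T_{n-1}}$ intervals of length at most $e^{-T_n}$, then $\nu_n(Z)\le2/R_n$.
\end{corollary}

\begin{proof}
Let $f:=\max\{0,1-e^{T_n}\operatorname{dist}(\cdot,Z)\}$. One has $\|f\|_{L^1}\le3e^{T_{n-1}-T_n}$ and, by the Lipschitz bound, $\|f-f*\varphi_{T_n}\|_\infty\le Ce^{-T_n}$. By Proposition~\ref{prop:smooth},
\[
\nu_n(Z)\le\int f\,d\nu_n\le Ce^{-T_n}+\frac1{R_n}+\|f\|_{L^1}\|\varphi_{T_{n-1}}\|_\infty\le\frac2{R_n}.\qedhere
\]
\end{proof}

\subsection{Survival of the Construction and Proof of the Theorem}\label{sec:end}

So far, nothing has been said about the probability of the events $\cA_n$. It is controlled by the smoothing obtained at an earlier step.

\begin{proposition}\label{prop:survive}
The event $\cG_\infty:=\bigcap_n\cG_n$ satisfies
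\[
\PP[\cG_\infty]\ge k^{-d-1},\qquad\sum_{n\ge0}\PP[\cG_n\setminus\cG_\infty]<\infty.
\]
\end{proposition}

\begin{proof}
Fix an integer $n_*\geq4$ such that $\alpha B^{n_*-4}\ge2$. It does not depend on $k$.

First, $Z_j\cap I=\emptyset$ whenever $L_j\le R_{n_*}$. Otherwise, by Lemma~\ref{lem:exceptional}(i) and \eqref{eq:constants}, a $j$-box $Q$ satisfies
\[
\|A_Q\|>\lambda_W-6\eta_j\ge2d-\frac1{2k}-\frac1{2L_j^2}
\]
with probability greater than $\pi_j/2$. If $L_j\le\sqrt k$, this contradicts \eqref{eq:top}. If $\sqrt k<L_j\le R_{n_*}$, it contradicts Lemma~\ref{lem:lifshitz}, since $\#Q$ and $1/\pi_j$ are bounded by a fixed power of $k$. Hence $\cG_{n-1}\subset\cA_n$ for $n\le n_*+1$.

Now let $n\ge n_*+2$ and $m:=n-n_*$. On $\cG_{n-1}\setminus\cA_n$, one has $\lambda_{n-2}\in Z_j$ for some $j\le j_n$. If $j>j_{n-1}$, the intervals forming $Z_j$ have length at most $8\eps_{n-1}$. If $j\le j_{n-1}$, then $\lambda_{n-3}\notin Z_j$, while $|\lambda_{n-2}-\lambda_{n-3}|\le\eps_{n-1}$ by \eqref{eq:cauchy}. In this case, $\lambda_{n-2}$ is within $\eps_{n-1}$ of an endpoint of one of the intervals forming $Z_j$.

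By \eqref{eq:cauchy}, it follows that $\lambda_m$ lies in a deterministic union of at most $R_n^C\le e^{T_{m-1}}$ intervals, each of length at most
\[
8\eps_{n-1}+4\exp(-R_m^{0.6})\le e^{-T_m}.
\]
The last inequality uses \eqref{eq:scales} and the choice of $n_*$. Since $\cG_{n-1}\subset\cG_m$, Corollary~\ref{cor:avoid} gives $\PP[\cG_{n-1}\setminus\cA_n]\le2/R_m$.

Together with Corollary~\ref{cor:step}, this shows that $\PP[\cG_{n-1}\setminus\cG_n]$ is at most $R_{n+1}^{-2}$ for $1\le n\le n_*+1$, and at most $R_{n+1}^{-2}+2/R_{n-n_*}$ for larger $n$. These bounds decay doubly exponentially, which gives the second claim. Their sum is at most $1/R_0$. By \eqref{eq:o} and Lemma~\ref{lem:lifshitz}, $\PP[\cG_0]\ge\theta(2k+3)^{-d}-1/R_0$. The first claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On $\cG_\infty$, \eqref{eq:cauchy} shows that $\lambda_n$ converges to some $\lambda\in I$, with $|\lambda-\lambda_n|\le2\exp(-R_n^{0.6})$. It also shows that $\psi_n$ converges in $\ell^2$ to some $\psi$. Let $\nu$ be the law of $\lambda$ restricted to $\cG_\infty$. Comparing $\nu$ with $\nu_n$ and using Proposition~\ref{prop:smooth}, one gets for $n\geq2$
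\[
\|\nu*(\varphi_{T_n}-\varphi_{T_{n-1}})\|_{L^1}\le\frac1{R_n}+C\,\PP[\cG_n\setminus\cG_\infty]+C\exp(2T_n-R_n^{0.6}).
\]
The right side is summable by Proposition~\ref{prop:survive}. So $\nu*\varphi_{T_n}$ converges in $L^1$. It also converges weakly to $\nu$. Hence $\nu$ is absolutely continuous.

Let $\mathcal W$ be the event that $\{w_0,o\}$ and all edges inside $W$ are open, and that all other edges incident to $W$ are closed. It has probability at least $e^{-Ck^d}$. It is independent of the edges outside $W$, which determine $\cG_\infty$ and $\lambda$. On $\cG_\infty\cap\mathcal W$, define $\Psi$ by
\[
\Psi(w_0):=1,\qquad\Psi|_{W\setminus\{w_0\}}:=(\lambda-\bar A_{W\setminus\{w_0\}})^{-1}\iota,\qquad\Psi|_{\Z^d\setminus W}:=\psi.
\]
Let $n\to\infty$ in $(\lambda_n-A_{D_n})\psi_n=\one_o$ and in $\psi_n(o)=g(\lambda_n)$. This gives $A\Psi=\lambda\Psi$. Moreover, $\|\Psi\|^2=\dot g(\lambda)+\|\psi\|^2\le k^{10d}$. So the spectral measure of $A$ at $w_0$ has mass at least $k^{-10d}$ at $\lambda$. Taking expectations,
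\[
\mu\ge k^{-10d}\,\PP[\mathcal W]\,\nu.
\]
The right side is an absolutely continuous measure on $[\lambda_W,2d]$. By Proposition~\ref{prop:survive}, its mass is at least $e^{-Ck^d}$. Since $2d-\lambda_W\le Ck^{-2}$, the theorem follows by taking $k=\lceil C'\delta^{-1/2}\rceil$ with $C'$ large.
\end{proof}

\subsection{Bibliographical Comments}

Keeping a sparse set of variables free for resampling goes back to Bourgain and Kenig \cite{BK}, where it serves to prove anti-concentration. Chulaevsky \cite{Ch} obtains a smooth density of states from the cumulative effect of many distant discrete variables. There, these variables act through a prescribed long-range potential. Here they act through the random eigenfunction, which is why Section~\ref{sec:well} is needed. The summation of smoothing gains over scales, each gain coming from many independent terms of the right size, is used by Kittle \cite{Ki} for self-similar measures.

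\end{document}
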